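\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{On the kinetic and hydrodynamic limits of the ideal anyon gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we derive the Chern-Simons-Vlasov (CSV) system from the Schr\"odinger dynamics of $N$ ideal anyons. The anyons carry point fluxes, and the Hamiltonian is not regularized. Let $\alpha$ be the statistics parameter, measured from the fermionic point. If $\alpha\sqrt N$ has a finite limit, then for all times, and for arbitrary initial states of bounded energy per particle, the limit points of the gauge-invariant Wigner functions solve the infinite CSV hierarchy and are mixtures of weak solutions of the CSV system. For well-prepared data, chaos propagates as long as the limiting solution is regular. If instead $\alpha\sqrt N\to\infty$, with $\alpha\to0$ arbitrarily slowly, then the gas at zero temperature follows regular solutions of the compressible Euler equations. No ergodic hypothesis is made.
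\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The ideal anyon gas}

The Hamiltonian of $N$ ideal anyons in the plane is
\begin{equation}\label{H}
H=\frac12\sum_{j=1}^N D_j^2,\qquad D_j=p_j+\alpha\sum_{k\ne j}K(x_j-x_k),\qquad K(x)=\frac{x^\perp}{|x|^2},
\end{equation}
where $p=-i\nabla$ and $(a,b)^\perp=(-b,a)$. It acts on antisymmetric functions, so that $\alpha=0$ gives free fermions. We take the Friedrichs extension from test functions supported away from the diagonals $x_j=x_k$. We identify $\R^2$ with $\mathbb C$, so that $K=\nabla\arg$.

Throughout, $0<\alpha=\alpha_N\le\frac12$ tends to zero. (Negative $\alpha$ is obtained by a reflection.) The initial state is a pure or mixed density matrix $\Gamma_N$ with
\begin{equation}\label{energy}
\Tr (H\Gamma_N)\le CN.
\end{equation}
A gas of unit density has diameter of order $L:=\sqrt N$, and we use the macroscopic variables $T=t/L$ and $Y=x/L$. Expectation at time $t=LT$ is written $\la\,\cdot\,\ra_T$. In velocity integrals, $dv$ always stands for Lebesgue measure divided by $(2\pi)^2$.

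The position and the velocity of a particle are $x_j$ and $D_j$. Their joint distribution is described by the usual gauge-invariant Wigner observables
\begin{equation}\label{W}
\W(\phi)=\frac1N\sum_{j=1}^N\iint\phi\Big(\frac{x_j+\eta/2}{L},v\Big)e^{-iv\cdot\eta}\,e^{i\eta\cdot D_j}\,dv\,d\eta,\qquad\phi\in\mathcal S(\R^4).
\end{equation}
Here $e^{i\eta\cdot D_j}$ is parallel transport along a segment:
\begin{equation}\label{transport}
e^{i\eta\cdot D_j}\Psi=\exp\Big(i\alpha\sum_{k\ne j}\Arg\frac{x_j+\eta-x_k}{x_j-x_k}\Big)\Psi(\dots,x_j+\eta,\dots).
\end{equation}
The norm of $\W(\phi)$ is bounded by a Schwartz seminorm of $\phi$, uniformly in $N$. The density, current and stress of a wave function $\Psi$ are
\[
(\rho_N,J_N,S_N)(Y)=N\,\mathrm{Re}\int\big(|\Psi|^2,\ \overline\Psi D_1\Psi,\ \overline{D_1\Psi}\otimes D_1\Psi\big)(LY,x_2,\dots,x_N)\,dx_2\cdots dx_N,
\]
and these extend linearly to mixed states. Thus $\int\rho_N\,dY=1$.

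\subsection{The infinite Chern-Simons-Vlasov hierarchy}

Let $\cM$ and $\cX$ be the sets of measurable functions $m(v)$ and $f(Y,v)$ with values in $[0,1]$. Both are compact and metrizable in the weak-$*$ topology. Put
\[
\rho_m=\int m\,dv,\qquad J_m=\int vm\,dv,\qquad F[m](v)=2\pi(\rho_mv-J_m)^\perp .
\]
The Chern-Simons-Vlasov system with coupling $\beta\ge0$ is
\begin{equation}\label{CSV}
\partial_Tf+v\cdot\nabla_Yf+\beta F[f(T,Y,\cdot)]\cdot\nabla_vf=0 .
\end{equation}
The force is the Lorentz force of the magnetic field $2\pi\beta\rho_f$ and the electric field $-2\pi\beta J_f^\perp$, which are the fields prescribed by the Chern-Simons field equations. It is a purely quantum effect, since a classical particle feels no force from a point flux. Kinetic descriptions of this type come from the theory of composite fermions \cite{HLR}.

A \emph{weak solution} is a path $f\in C([0,\infty);\cX)$ with $\la v\ra^2f\in L^1_{\rm loc}([0,\infty);L^1(\R^4))$ and
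\[
\frac{d}{dT}\la f,\phi\ra=\mathcal V_\phi(f):=\la f,\ v\cdot\nabla_Y\phi+\beta F[f]\cdot\nabla_v\phi\ra,\qquad\phi\in\mathcal S(\R^4).
\]
If $\mathbb P$ is a probability measure on weak solutions, then $f^{(k)}=\int f^{\otimes k}d\mathbb P$ solves the infinite hierarchy
\begin{equation}\label{hier}
\Big(\partial_T+\sum_{j=1}^kv_j\cdot\nabla_{Y_j}\Big)f^{(k)}+2\pi\beta\sum_{j=1}^k\int(v_j-v_{k+1})^\perp\cdot\nabla_{v_j}f^{(k+1)}\big|_{Y_{k+1}=Y_j}\,dv_{k+1}=0,
\end{equation}
the restriction to $Y_{k+1}=Y_j$ being taken under the $\mathbb P$-integral. This is the kinetic counterpart of the infinite Chern-Simons-Schr\"odinger hierarchy of X.~Chen and Smith \cite{CS}. They took their hierarchy as a starting point and left open how Chern-Simons dynamics arises from finitely many anyons. We answer that question near Fermi statistics.

\subsection{Main results}

Our main theorem assumes nothing about the initial state beyond \eqref{energy}.

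\begin{thm}[Derivation of the hierarchy]\label{thm:main}
Let $\alpha\sqrt N\to\beta\in[0,\infty)$. Every subsequence has a further subsequence for which there is a probability measure $\mathbb P$ on global weak solutions of \eqref{CSV} such that
\begin{equation}\label{conv}
\la\W(\phi_1)\cdots\W(\phi_k)\ra_T\longrightarrow\int\prod_{i=1}^k\la f(T),\phi_i\ra\,d\mathbb P(f)
\end{equation}
locally uniformly in $T\ge0$, for all $k$ and all $\phi_i\in\mathcal S(\R^4)$. Moreover, $(\rho_N,J_N)\to\int(\rho_f,J_f)\,d\mathbb P$ as distributions in $(T,Y)$.
\end{thm}

Write $Z=(Y,v)$. We call a solution of \eqref{CSV} \emph{regular} on $[0,T_*]$ if $f=(1+e^h)^{-1}$, where $h$ is locally Lipschitz and
\begin{equation}\label{regular}
C^{-1}|Z|^2-C\le h\le C\la Z\ra^2,\qquad|\nabla_Zh|\le C\la Z\ra .
\end{equation}
Let $\sigma(s)=-s\log s-(1-s)\log(1-s)$. We call $\Gamma_N$ \emph{well prepared} for $f_0\in\cX$, where $\iint f_0=1$, if $\la\W(\phi)\ra_0\to\la f_0,\phi\ra$ for all $\phi$ and
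\begin{equation}\label{prepared}
\int\big(|Y|^2\rho_N+\tr S_N\big)\big|_{T=0}\,dY\to\iint|Z|^2f_0,\qquad
\liminf_{N\to\infty}\frac{-\Tr\Gamma_N\log\Gamma_N}{N}\ge\iint\sigma(f_0).
\end{equation}

\begin{thm}[Propagation of chaos]\label{thm:chaos}
Let $\alpha\sqrt N\to\beta\in[0,\infty)$, let $f$ be a regular solution on $[0,T_*]$, and let $\Gamma_N$ be well prepared for $f(0)$. Then, along the full sequence and uniformly on $[0,T_*]$,
\[
\la\W(\phi_1)\cdots\W(\phi_k)\ra_T\longrightarrow\prod_{i=1}^k\la f(T),\phi_i\ra .
\]
\end{thm}

When $\alpha\sqrt N\to\infty$, the cyclotron radius $1/\alpha$ is much smaller than the gas, and the limit is
\begin{equation}\label{Euler}
\partial_T\varrho+\dive(\varrho u)=0,\qquad\partial_T(\varrho u)+\dive(\varrho u\otimes u)+\nabla(\pi\varrho^2)=0 .
\end{equation}
We call a solution of \eqref{Euler} \emph{regular} if $\varrho=r_+$, where $(r,u)\in C^1([0,T_*]\times\R^2)$ equals a constant $(-r_\infty,0)$, $r_\infty\ge0$, outside a compact set, and
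\begin{equation}\label{Eulerreg}
|\partial_Tr+\dive(ru)|+|\partial_Tu+u\cdot\nabla u+2\pi\nabla r|^2\le Cr_- .
\end{equation}
This class contains the local solutions with data $\sqrt\varrho,u\in C_c^\infty$ constructed in \cite{MUK}. By extension across the boundary, it also contains droplets which are smooth up to a smooth free boundary on which $\nabla\varrho\ne0$.

\begin{thm}[Hydrodynamic limit]\label{thm:euler}
Let $\alpha\to0$ and $\alpha\sqrt N\to\infty$. Let $(\varrho,u)$ be a regular solution of \eqref{Euler} on $[0,T_*]$ with $\int\varrho=1$. Suppose that at $T=0$
\[
(\rho_N,J_N)\to(\varrho,\varrho u)\ \text{ in }\mathcal D'(\R^2),\qquad\frac1N\Tr(H\Gamma_N)\to\int\Big(\frac12\varrho|u|^2+\pi\varrho^2\Big)dY .
\]
Then $(\rho_N,J_N)\to(\varrho,\varrho u)$ in $\mathcal D'(\R^2)$ uniformly on $[0,T_*]$. Moreover, with $f=\mathbf 1(|v-u|^2<4\pi\varrho)$, we have $\int_0^{T_*}\big\la|\W(\phi)-\la f(T),\phi\ra|^2\big\ra_T\,dT\to0$ for all $\phi\in\mathcal S(\R^4)$.
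\end{thm}

Thus statistics alone turns the ideal gas into a fluid. The threshold $\alpha\sim N^{-1/2}$ cannot be lowered, because Theorem \ref{thm:main} gives free transport below it. In \S\ref{sec:data} we check that regular solutions of \eqref{CSV} exist locally, and that there are initial states satisfying the hypotheses of Theorems \ref{thm:chaos} and \ref{thm:euler}.

To our knowledge, these are the first effective evolution equations derived from the ideal anyon Hamiltonian. The closest earlier work is that of Girardot and Rougerie \cite{GR}, who derived the Vlasov energy in the scaling $\alpha=\beta/\sqrt N$ for ground states of anyons with smeared fluxes. For the dynamics of smeared anyons near Bose statistics, see Girardot and Lee \cite{GL} and Lee and Triay \cite{LT}. For the corresponding static problem, see \cite{LuRo,ALG}. For mean-field dynamics of fermions with scalar pair potentials, see \cite{NS,BPS,CLS}. The force in \eqref{CSV} is local, and so is one derivative more singular than a Coulomb force. For the sound mode of the anyon gas, of which \eqref{Euler} is the nonlinear form, see the physics papers \cite{FHL,CWWH}. For compressible Euler limits of quantum systems, see \cite{CSWZ} in the case of bosons, and \cite{NY}, which assumes ergodicity and cutoff conditions, in the case of fermions.

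We obtain no rates of convergence, and we treat neither fixed $\alpha$ nor the almost-bosonic scaling. We do not know whether weak solutions of \eqref{CSV} are unique.

Finally, we comment on the proof. As in \cite{CHPS,CS}, the hierarchy is represented by a de Finetti measure. A gauge attached to the point of observation makes the Heisenberg equations local. We close them by a one-block and a two-block argument, in the language of hydrodynamic limits. The first classifies the space-time invariant states of free fermions; compare \cite{LR} for clustering states and \cite{ES} for the classical gas. The second is a many-body form of velocity averaging \cite{GLPS}, proved with defect measures as in \cite{Ge}; see \cite{GM} for one-body Wigner functions. Theorems \ref{thm:chaos} and \ref{thm:euler} then use the relative entropy method \cite{Da,Yau} in its measure-valued form \cite{BDS}.

\section{Proof of the Main Theorem}

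We first state three main estimates and deduce Theorem \ref{thm:main} from them and from an averaging lemma. The proofs of these four statements are in \S\ref{sec:nonlinear} and \S\ref{sec:local}.

\subsection{Setup}

We regard $e^{-itH}\Gamma_N^{1/2}$ as a wave function with values in an auxiliary Hilbert space, and we pass to subsequences without comment. Constants may depend on the observables and test functions, but not on $N$, $\alpha$, or the base point $y$. The form domain of $H$ is the antisymmetric part of $H^1$ (Lemma \ref{lem:hardy}). Commutators with $H$, with $H_0=\frac12\sum p_j^2$, and with $P=\sum p_j=\sum D_j$ are forms on this space.

For a square $Q$, let $n_Q=\sum_j\mathbf 1_Q(x_j)$ and
\[
e_Q(\Psi)=\sum_j\int\mathbf 1_Q(x_j)\big(|D_j\Psi|^2+|\Psi|^2\big).
\]
Put $\|\Psi\|_y^2=\|\Psi\|^2+e_{y+Q}(\Psi)$, where $Q$ is a fixed square centered at $0$ which, like a constant, may grow from one occurrence to the next. Put $\|\Psi\|_E^2=\|\Psi\|^2+N^{-1}\la\Psi,H\Psi\ra$. Then
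\begin{equation}\label{average}
\int e_{LY+Q}(\Psi)\,dY\lesssim\|\Psi\|_E^2,
\end{equation}
and the right side is bounded along the evolution. We write $O_y(\epsilon)$ for a form bounded by $C\epsilon\|\Phi\|_y\|\Psi\|_y$.

Fix a smooth nonincreasing $\zeta$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and write $\zeta(x)=\zeta(|x|)$ for vectors. Define
\[
\theta(x,x')=\big(1-\zeta(x'/\la x\ra)\big)\Arg(1-x/x'),\qquad\Theta(x,x')=\theta(x,x')+\theta(x',x),
\]
\[
U=\exp\Big(i\alpha\sum_{j<k}\Theta(x_j,x_k)\Big),\qquad U_y=Ue^{iy\cdot P}.
\]
The function $\Theta$ is smooth and bounded, with bounded derivatives. We have
\[
\hat D_j:=UD_jU^*=p_j+\alpha\sum_{k\ne j}G(x_j,x_k),\qquad G(x,x')=K(x-x')-\nabla_x\Theta(x,x').
\]
The reason for this gauge is that
\begin{equation}\label{G}
G(x,x')=0\quad\text{if }|x'|\ge3\la x\ra,\qquad G(x,x')=K(x)\quad\text{if }|x|\ge3\la x'\ra .
\end{equation}
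Particles near the origin do not see distant ones, and distant particles see only how many are near the origin. Let $W_Q=\sum_j\mathbf 1_Q(x_j)|\sum_{k\ne j}G(x_j,x_k)|^2$. Then
\begin{equation}\label{expand}
UHU^*=H_0+\alpha H_1+\tfrac12\alpha^2W_{\R^2},\qquad UPU^*=P+\alpha P_1,
\end{equation}
where $H_1=\frac12\sum_{j\ne k}\{p_j,G(x_j,x_k)\}$ and $P_1=\sum_{j\ne k}G(x_j,x_k)$. In brackets of two vectors, the scalar product is understood.

Let $\psi(x)$ and $a(u)=\int\bar u\psi$ be the fermionic annihilation operators. Let $\fA_1$ be the span of the $a^*(u)a(u')$ with $u,u'\in C_c^\infty$, and let $\fA$ be the unital algebra it generates. Translation by $z$ is denoted $\tau_z$. If $A=\sum_jo_j\in\fA_1$, we define its symbol $g_A$ and its current $A'$ by
\[
g_A(v)=\la\mathsf e_v,o\,\mathsf e_v\ra,\quad\mathsf e_v(x)=e^{iv\cdot x},\qquad A'=\sum_jo'_j,\quad o'=\tfrac12\{p,o\}.
\]
Then $g_{A'}=vg_A$ and $[H_0,A]=[P,A']$. The symbols are dense in $\mathcal S(\R^2)$. For $m\in\cM$, let $\omega_m$ be the quasi-free state with one-particle density matrix $m(p)$ and no pairing, so that $\omega_m(A)=\la m,g_A\ra$.

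On the Fock space over $L^2(Q)$, let $\cT_Q=1+\int_Q(\nabla\psi^*\cdot\nabla\psi+\psi^*\psi)$, with Neumann conditions. This operator has compact resolvent. We call a number-preserving form $X$ on that space \emph{compact} if $\cT_Q^{-1/2}X\cT_Q^{-1/2}$ is compact. Elements of $\fA$ are examples. We move such a form to the point $y$ and cut off high densities by setting
\[
X(y)=U_y^*XU_y,\qquad\wt X(y)=\chi_yX(y)\chi_y,\qquad\chi_y=\zeta\Big(\frac1M\sum_j\xi(x_j-y)\Big),\qquad M=\alpha^{-7/10}.
\]
Here $\xi\in C_c^\infty$, $0\le\xi\le1$, equals $1$ on a square which is sufficiently large for the observables at hand. In particular $\chi_y$ commutes with $X(y)$.

\subsection{The Main Estimates}

\begin{thm}\label{thm:local}
For every square $Q$ and every $A\in\fA$,
\begin{gather}
\|n_{y+Q}\Psi\|^2\lesssim e_{y+Q}(\Psi),\label{n}\\
\|\cT_Q^{1/2}U_y\chi_y\Psi\|\lesssim\|\Psi\|_y,\qquad\alpha^2\|W_Q^{1/2}U_y\chi_y\Psi\|^2\lesssim\alpha^{21/20}\|\Psi\|_y^2,\label{T}\\
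\|\wt A(y')\Psi\|_y\lesssim\|\Psi\|_y,\qquad\|\wt A(y')\Psi\|_E\lesssim\|\Psi\|_E,\label{bdd}\\
[H,\wt A(y)]=\wt{[H_0,A]}(y)+O_y(\alpha),\qquad i\nabla_y\wt A(y)=\wt{[P,A]}(y)+O_y(\alpha).\label{free}
\end{gather}
If $A\in\fA_1$, then $C_A:=i[H_1,A]-i[P_1,A']$ is a compact form, and
\begin{equation}\label{Heis}
i[H,\wt A(y)]+\nabla_y\cdot\wt{A'}(y)=\alpha\,\wt{C_A}(y)+O_y(\alpha^{21/20}).
\end{equation}
\end{thm}

\begin{thm}\label{thm:ergodic}
Let $\omega$ be a state on the $C^*$-algebra generated by the $a(u)$ which is invariant under translations and under the free evolution. Then $\omega=\int\omega_m\,\nu(dm)$ for a unique probability measure $\nu$ on $\cM$, which depends measurably on $\omega$.
\end{thm}

\begin{thm}\label{thm:force}
If $A\in\fA_1$, $m\in\cM$ and $\int\la v\ra^2m<\infty$, then $\omega_m(C_A)=\int mF[m]\cdot\nabla g_A\,dv$.
\end{thm}

\subsection{Proof Assuming the Main Estimates}

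By \eqref{n}, we have $\|(1-\chi_y)\Psi\|\lesssim M^{-1}\|\Psi\|_y$. Hence the cutoff has no effect on limits of bounded observables. For $\varphi\in C_c^\infty(\R^2)$ and $A\in\fA_1$, set
\[
B(\varphi,A)=\int\varphi(Y)\wt A(LY)\,dY .
\]
These operators are uniformly bounded for $\|\cdot\|$, $\|\cdot\|_y$ and $\|\cdot\|_E$.

\begin{lem}\label{lem:phase}
For $A_1,A_2\in\fA$, the operators $\wt A_1(y)$ and $\wt A_2(y')$ commute when $|y-y'|$ exceeds a constant. For $A\in\fA_1$ and fixed $z$,
\begin{gather}
\|(A(y+z)-(\tau_zA)(y))\Psi\|\lesssim\alpha^{1/2}\|\Psi\|_y,\label{shift}\\
\|(\W(\varphi\otimes g_A)-B(\varphi,A))\Psi\|\lesssim(L^{-1}+M^{-1/2})\|\Psi\|_E.\label{WB}
\end{gather}
\end{lem}

\begin{proof}
For $A\in\fA_1$, the operator $A(y)$ moves one particle from $x'$ to $x_j$ with amplitude
\[
o(x_j-y,x'-y)\exp\Big(i\alpha\sum_{k\ne j}\big[\Theta(x'-y,x_k-y)-\Theta(x_j-y,x_k-y)\big]\Big).
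\]
Each bracket is bounded. When $x_k$ is outside a fixed square about $y$, it equals $\Arg\frac{x'-x_k}{x_j-x_k}$. If $x_j$ moves near $y$ and $x_k$ moves near a distant point $y'$, then in either order their mutual phase is the total increment of one branch of $\alpha\arg(x_j-x_k)$. This gives the commutation.

The two operators in \eqref{shift} differ only in the phases due to the $n$ particles in a fixed square, and both preserve $n$. For given $n$, their difference has norm $\lesssim\min(1,\alpha n^2)\le\alpha^{1/2}n$. Now use \eqref{n}.

For \eqref{WB}, note that $\int o(x-y,x'-y)\,dy=\int g_A(v)e^{iv\cdot(x-x')}dv$. Comparing with \eqref{W} and \eqref{transport}, we bound the left side by a constant times $L^{-1}\|\Psi\|+N^{-1}\sum_j\|\min(1,n_j/M)\Psi\|$, where $n_j$ counts the particles within a fixed distance of $x_j$. Finally, $\sum_j\la\Psi,n_j\Psi\ra\lesssim\int\|n_{y+Q}\Psi\|^2dy\lesssim N\|\Psi\|_E^2$.
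\end{proof}

By separability, we may assume that
\[
\la U_{LY}^*AU_{LY}\ra_T\rightharpoonup\omega_{T,Y}(A)\quad\text{weakly-}*\text{ in }L^\infty(dT\,dY)
\]
for all $A$ in the $C^*$-algebra, where $\omega_{T,Y}$ is a state for almost every $(T,Y)$. It vanishes on monomials that change the particle number. Up to factors of $i$, the expectations of the left sides in \eqref{free} are $L^{-1}\partial_T$ and $L^{-1}\nabla_Y$ of bounded functions. Hence $\omega_{T,Y}$ vanishes on $[H_0,A]$ and $[P,A]$. This holds almost everywhere for a countable set of monomials, and by continuity for all monomials with test functions in $H^2$. So $\omega_{T,Y}$ is invariant, and Theorem \ref{thm:ergodic} gives
\[
\omega_{T,Y}=\int\omega_m\,\nu_{T,Y}(dm).
\]
We write $\E$ for the integral against $\nu_{T,Y}$, and $\bar m=\E m$.

\begin{lem}\label{lem:mean}
Let $\alpha L\to\beta\in[0,\infty]$. In the sense of distributions,
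\begin{equation}\label{moments}
\rho_N\to\rho_{\bar m},\qquad J_N\to J_{\bar m},\qquad S_N\to\int v\otimes v\,\bar m\,dv+\mathfrak D,
\end{equation}
where $\mathfrak D$ is a nonnegative matrix-valued measure. Moreover,
\begin{align}
\partial_T\bar m+v\cdot\nabla_Y\bar m+\beta\dive_v\E(mF[m])&=0\quad\text{if }\beta<\infty,\label{mean}\\
\dive_v\E(mF[m])&=0\quad\text{if }\beta=\infty.\label{isotropy}
\end{align}
\end{lem}

\begin{proof}
Averaging over a microscopic square $Q$ does not change distributional limits. Let $(u_i)\subset C_c^\infty(Q)$ be an orthonormal basis of $L^2(Q)$, and let $b\in\R^2$. Then
\[
\int_Q\|b\cdot p\psi(x)\Phi\|^2dx=\sum_i\|a(b\cdot pu_i)\Phi\|^2 .
\]
Take $\Phi=U_y\chi_y\Psi$, replace $p$ on the left by $\hat D$ using \eqref{T}, and pass to the limit in finitely many terms on the right. This gives $\mathfrak D\ge0$. The same argument without derivatives gives $\int\rho_{\bar m}\,dY\le1$. In particular, $\E\,\omega_m(\cT_Q)$ is locally integrable.

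Given a compact form $X$ and $\epsilon>0$, there is $A\in\fA$, supported in $Q$, with
\begin{equation}\label{approx}
\|\cT_Q^{-1/2}(X-A)\cT_Q^{-1/2}\|\le\epsilon .
\end{equation}
Indeed, truncate $X$ by spectral projections of $\cT_Q$ and apply Kaplansky's density theorem. Strong convergence becomes norm convergence because $\cT_Q^{-1/2}$ is compact. By \eqref{T} and \eqref{average}, it follows that $\la\wt X(LY)\ra_T\to\E\,\omega_m(X)$ in distributions.

The number $n_Q$ and the current $\mathrm{Re}\int_Q\psi^*p\psi$ are compact forms, since $n_Q^2\lesssim\cT_Q$. The region $\chi_y\ne1$ contributes $O_y(M^{-1/2})$ to the density and to the covariant current, by \eqref{n}. Together with \eqref{T}, this proves \eqref{moments}. Equations \eqref{mean} and \eqref{isotropy} follow from Theorem \ref{thm:force} after multiplying \eqref{Heis} by $L$ and by $\alpha^{-1}$, respectively.
\end{proof}

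We now assume $\beta<\infty$ and prove Theorem \ref{thm:main}.

\emph{Step I. (The de Finetti measure)} By Lemma \ref{lem:phase}, the commutator of $B(\varphi,A)$ with any $\wt A_1(y)$, and hence with any other $B$, has norm $O(1/N)$. By \eqref{Heis}, the form $L[H,B(\varphi,A)]$ is bounded for $\|\cdot\|_E$. So the expectations of products of $B$'s are uniformly Lipschitz in $T$, and we may assume that they converge locally uniformly. By \eqref{WB} and density, the same is true for products of $\W$'s.

For each $T$, the limit is a positive functional on a commutative algebra. Its GNS representation consists of commuting bounded operators which depend linearly and continuously on $\phi$. By the spectral theorem, the limit equals $\int\prod_i\la f,\phi_i\ra\,\mu_T(df)$ for a probability measure $\mu_T$ on tempered distributions. For $\varphi\ge0$ we have $0\le B(\varphi,a^*(u)a(u))\le\iint\varphi\otimes|\hat u|^2$. Letting $|\hat u|^2$ range over translates of approximate identities, we find that $\mu_T$ is carried by $\cX$.

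\emph{Step II. (The local state is determined by $f$)} Let $b(f)$ be a polynomial in the variables $\la f,\varphi\otimes g_A\ra$, and let $B$ be the corresponding polynomial in the $B(\varphi,A)$. For $A\in\fA$, let $\Omega_{T,Y}(b,A)$ be the weak-$*$ limit of $\la B\wt A(LY)\ra_T$. Then
\[
|\Omega(b,A)|\le\|A\|\,\|b\|_{L^2(\mu_T)},\qquad\Omega(|b|^2,A^*A)\ge0 .
\]
So $\Omega$ extends to $b\in C(\cX)$, and $\Omega(b,\cdot)$ is positive when $b\ge0$. It is also invariant, by \eqref{free}, \eqref{bdd} and $[H,B]=O(1/L)$. Theorem \ref{thm:ergodic} represents it by a measure on $\cM$ which is linear and positive in $b$. We obtain a joint law of $(f,m)$ on $\cX\times\cM$, with marginals $\mu_T$ and $\nu_{T,Y}$, such that $\Omega(b,A)=\E[b(f)\omega_m(A)]$.

Integrating against $\varphi(Y)$ and recalling the definition of $B(\varphi,A)$, we get $\E[m\,|\,f]=f(Y,\cdot)$ for almost every $(T,Y)$. The next lemma, proved in \S\ref{sec:avg}, says that the conditional variance is zero.

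\begin{lem}[Velocity averaging]\label{lem:avg}
For nonnegative $\vartheta\in C_c^\infty(0,\infty)$, real $\varphi\in C_c^\infty(\R^2)$ and $g\in C_c(\R^2)$,
\begin{equation}\label{avg}
\iint\vartheta(T)\varphi(Y)^2\Big[\int|\la m,g\ra|^2d\nu_{T,Y}-\int|\la f(Y,\cdot),g\ra|^2d\mu_T\Big]dY\,dT=0 .
\end{equation}
\end{lem}

Thus $m=f(Y,\cdot)$ almost surely.

\emph{Step III. (Closing the hierarchy)} Let $B_i=B(\varphi_i,A_i)$ and $\phi_i=\varphi_i\otimes g_{A_i}$. By \eqref{Heis} and \eqref{bdd},
\[
\frac d{dT}\la B_1\cdots B_k\ra_T=\sum_i\int\big\la B_1\cdots B_{i-1}\big(\nabla\varphi_i\cdot\wt{A_i'}(LY)+\beta\varphi_i\wt{C_{A_i}}(LY)\big)B_{i+1}\cdots B_k\big\ra_T\,dY+o(1).
\]
Replacing $C_{A_i}$ by an element of $\fA$ as in \eqref{approx} costs $O(\epsilon)$, by \eqref{T} and \eqref{bdd}. We then commute this element to the right, pass to the limit with Step II, and let $\epsilon\to0$. Theorem \ref{thm:force} yields
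\[
\frac d{dT}\int\prod_i\la f,\phi_i\ra\,d\mu_T=\sum_i\int\mathcal V_{\phi_i}(f)\prod_{j\ne i}\la f,\phi_j\ra\,d\mu_T ,
\]
which is \eqref{hier}.

Embed $\cX$ in $\R^{\mathbb N}$ using countably many such $\phi_i$ with dense span in $\mathcal S$. By polynomial approximation, $\mu_T$ solves the continuity equation for the vector field $(\mathcal V_{\phi_i})_i$, tested on smooth cylindrical functions. Each component is integrable, since $\iint\la v\ra^2\bar m\le C$. The superposition principle \cite[Theorem 7.1]{AT} states that a weakly continuous solution with these properties is the family of time marginals of a probability measure on integral curves. Applying it on successive unit intervals and gluing, we obtain $\mathbb P$. The integral curves are almost surely weak solutions, and \eqref{moments} gives the last assertion of Theorem \ref{thm:main}. \qed

\section{Identification of the Nonlinear Part}\label{sec:nonlinear}

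\subsection{Invariant states}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
By Wick's rule and the Riemann-Lebesgue lemma, any representing measure satisfies
\[
\int\prod_j\la m,g_{A_j}\ra\,d\nu=\lim_{z\to\infty}\omega\Big(\prod_j\tau_{jz}A_j\Big).
\]
This gives uniqueness and measurability. For existence, the Krein-Milman theorem reduces us to showing that an extremal invariant state $\omega$ is some $\omega_m$.

We work in the GNS representation, with cyclic vector $\Omega$. Write $X(s)$, $s\in\R^{1+2}$, for the space-time translates of $X$. Spatial averages of odd elements tend to zero in norm, and those of even elements are asymptotically central. So extremality implies that $\Omega$ spans the invariant vectors; see \cite[Theorem 4.3.17 and Example 5.2.21]{BR}.

Let $\Pi=\{(\pm|v|^2/2,v)\}\subset\R^{1+2}$. Call $b$ \emph{linear} if it is some $a(u)$ or $a^*(u)$. For linear $b,b'$, the scalar $\{b',b(s)\}$ is the Fourier transform of a finite measure on $\Pi$ which is absolutely continuous with respect to $dv$. A nonzero translate of $\Pi$ meets $\Pi$ in a $dv$-null set, so:
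\begin{itemize}
\item[($*$)] the convolution of such a measure with a finite measure having no atom at $0$ does not charge $\Pi$.
\end{itemize}
Let $X=b_1\cdots b_n$ with $n$ odd and the $b_j$ linear. Let $X_j$ be the product with $b_j$ omitted, and put
\[
X^\circ=X-\sum_j(-1)^{j-1}\omega(X_j)\,b_j .
\]
The function $\omega(\{X^{\circ*},X^\circ(s)\})$ is the Fourier transform of a positive measure which dominates the spectral measure of $X^\circ\Omega$. Use the anticommutation relations to move all translated factors to the right. The terms without contractions cancel, since both polynomials are odd. The terms with exactly one contraction combine into expressions
\[
\{b',b_j(s)\}\;\omega\big(X'\,(X_j(s)-\omega(X_j))\big)
\]
with $b'$ linear and $X'$ even. The measure of the second factor has no atom at $0$, because $\Omega$ spans the invariant vectors. In a term with two or more contractions, the second contraction supplies a convolution factor without atoms. Hence ($*$) applies to every term, and the spectral measure of $X^\circ\Omega$ does not charge $\Pi$.

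For linear $b$, the spectral measure of $b^*\Omega$ is dominated by the measure of $\{b,b^*(s)\}$, and so is carried by $\Pi$. Thus $\omega(bX^\circ)=0$, which is Wick's recursion. The spectral measures of $a^*(u)\Omega$ and $a(u')\Omega$ are absolutely continuous and lie on opposite sheets of $\Pi$, so $\omega(a(u)a(u'))=0$. By translation invariance, odd moments vanish and the one-particle density matrix is a multiplier $m(p)$.
\end{proof}

\subsection{The Lorentz force}

\begin{proof}[Proof of Theorem \ref{thm:force}]
Write $g=g_A$ and $G_{jk}=G(x_j,x_k)$. Then $C_A=\sum_{j\ne k}c_{jk}$, where
\[
c_{12}=i[w,o_1]-i[w',o'_1],\qquad w=\tfrac12\{p_1,G_{12}\}+\tfrac12\{p_2,G_{21}\},\qquad w'=G_{12}+G_{21}.
\]
By \eqref{G}, $c_{12}$ has compact support. Its singularities are integrable, since $\dive K=0$. Therefore
\[
\omega_m(C_A)=\iint m(v)m(v')\,\big\la\mathsf e_v\otimes\mathsf e_{v'}-\mathsf e_{v'}\otimes\mathsf e_v,\ c_{12}\,\mathsf e_v\otimes\mathsf e_{v'}\big\ra\,dv\,dv' .
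\]
We insert a large radial cutoff in $x_2$, which changes nothing, and integrate in $x_2$ first. This turns $w$ and $w'$ into operators in $x=x_1$.

\emph{Direct term.} Here $w$ becomes $\frac12\{p,a_1\}+v'\cdot a_2$, up to a constant, and $w'$ becomes $a_1+a_2$, where $a_1=\int G_{12}\,dx_2$ and $a_2=\int G_{21}\,dx_2$. The terms with $a_1$ add up to $\frac i2[p,\{a_1,o\}]$, which has zero expectation in a plane wave. On a large disc $\mathcal B$ with normal $\mathbf n$,
\[
a_2(x)=\int_{\mathcal B}K(x_2-x)\,dx_2-\int_{\partial\mathcal B}\Arg(1-x/x_2)\,\mathbf n=-\pi x^\perp-\pi x^\perp .
\]
Since $\la\mathsf e_v,i[x,o]\mathsf e_v\ra=-\nabla g$, the direct term is
\[
2\pi\big(v'\cdot\nabla^\perp g-\nabla^\perp\cdot(vg)\big)=2\pi(v-v')^\perp\cdot\nabla g(v).
\]

\emph{Exchange term.} Let $q=v-v'\ne0$. As the cutoff is removed, the $x_2$-integrals converge as oscillatory integrals. Put $\gamma(x)=\int e^{-iq\cdot x_2}\Theta(x,x_2)\,dx_2$.

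The part $K$ of $G$ contributes $0$ to $w'$ and $e^{-iq\cdot x}\hat K(q)\cdot(\frac{v+v'}2-p)$ to $w$. Because $\hat K(q)\cdot q=0$, this operator annihilates $\mathsf e_v$ and its adjoint annihilates $\mathsf e_{v'}$. So it drops out.

The part $-\nabla\Theta$ contributes
\[
w=-i\big([p^2/2,\gamma]+\tfrac12(|v|^2-|v'|^2)\gamma\big),\qquad w'=-i\big([p,\gamma]+q\gamma\big).
\]
By the Jacobi identity,
\[
\la\mathsf e_{v'},[w,o]\mathsf e_v\ra=i\la\mathsf e_{v'},[\gamma,[p^2/2,o]]\mathsf e_v\ra,\qquad
\la\mathsf e_{v'},[w',o']\mathsf e_v\ra=i\la\mathsf e_{v'},[\gamma,[p,o']]\mathsf e_v\ra .
\]
These are equal, so the exchange term vanishes. Integrating the direct term against $m(v)m(v')$ proves the theorem.
\end{proof}

\subsection{Velocity averaging}\label{sec:avg}

\begin{proof}[Proof of Lemma \ref{lem:avg}]
For $A\in\fA_1$, let $X_A(y)=\varphi(y/L)\wt A(y)$. Define finite measures $\hat c_{A_1,A_2}$ by
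\[
c_{A_1,A_2}(z):=\iint\vartheta(T)\,\la X_{A_1}(LY)^*X_{A_2}(LY+z)\ra_T\,dY\,dT=\int e^{iq\cdot z}\,\hat c_{A_1,A_2}(dq).
\]
By Plancherel's theorem, they form a positive sesquilinear family. A change of the cutoffs $\chi$ alters them by $o(1)$ in total variation. By \eqref{Heis}, we have $i[H,X_A]+\nabla_y\cdot X_{A'}=O_y(1/L)$. Apply this to both factors, use \eqref{bdd}, and integrate by parts in $T$ and $Y$. We get
\begin{equation}\label{divc}
\sup_z\big|\nabla_z\cdot(c_{A_1,A_2'}-c_{A_1',A_2})\big|\lesssim1/L .
\end{equation}
We collect all frequencies between the macroscopic and the microscopic scale into measures on the unit circle:
\[
\lambda_{A_1,A_2}(\kappa)=\lim_{\Lambda\to\infty}\lim_{N\to\infty}\int\kappa(q/|q|)\,\zeta_\Lambda(q)\,\hat c_{A_1,A_2}(dq),\qquad\zeta_\Lambda(q)=\zeta(\Lambda q)^2-\zeta(Lq/\Lambda)^2 .
\]
The limits are taken along subsequences. Since $\zeta_\Lambda\ge0$ for $L\ge\Lambda^2$, this family is again positive.

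We claim that the mass of $\lambda_{A,A}$ is the left side of \eqref{avg} with $g=g_A$. By \eqref{shift}, we have $c_{A,A}(z)\to\iint\vartheta\varphi^2\,\E\,\omega_m(A^*\tau_zA)$ for fixed $z$, and $\omega_m(A^*\tau_zA)\to|\la m,g_A\ra|^2$ as $z\to\infty$. Thus $\zeta(\Lambda q)^2$ gives the first term of \eqref{avg}. The multiplier $\zeta(Lq/\Lambda)$ turns $X_A$ into operators of the form $B(\cdot,A)$. By Step I, its square gives
\[
\int\vartheta\int\big\|\zeta(-i\nabla_Y/\Lambda)\big(\varphi\la f(Y,\cdot),g_A\ra\big)\big\|_{L^2_Y}^2\,d\mu_T\,dT,
\]
which tends to the second term. This proves the claim.

Consequently $|\lambda_{A_1,A_2}(\kappa)|\lesssim\|g_{A_1}\|_1\|g_{A_2}\|_1\|\kappa\|_\infty$. So $\lambda$ depends only on the symbols, and $\bar g_1(v)g_2(v')\kappa(q)\mapsto\lambda_{g_1,g_2}(\kappa)$ extends to a bounded functional on $L^1(\R^4;C(S^1))$. For smooth $\kappa$, a dyadic decomposition shows that the kernel of $\kappa(q/|q|)\zeta_\Lambda(q)/|q|$ has $L^1$ norm $O(L/\Lambda)$. Testing \eqref{divc} against this kernel gives
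\[
\lambda_{g_1,vg_2}(q\kappa)=\lambda_{vg_1,g_2}(q\kappa).
\]
Hence the functional is supported in $\{(v-v')\cdot q=0\}$.

Split $g\in C_c$ into $O(\delta^{-2})$ pieces $g_l$, supported within $2\delta$ of the points $v_l$ of $\delta\Z^2$, with $\|g_l\|_1\lesssim\delta^2$. The measure $\lambda_{g_l,g_{l'}}$ is supported where $|(v_l-v_{l'})\cdot q|\le4\delta$, and its variation is at most $\frac12(\lambda_{g_l,g_l}+\lambda_{g_{l'},g_{l'}})$. For given $q$ and $l$, only $O(\delta^{-1})$ indices $l'$ contribute. So
\[
\lambda_{g,g}(1)\lesssim\delta^{-1}\sum_l\|g_l\|_1^2\lesssim\delta .
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Propagation of Chaos}

In this section we prove Theorem \ref{thm:chaos}. The identity $\partial_T\rho_N+\dive J_N=0$ and conservation of energy show that $\mathcal Q_N=\int(|Y|^2\rho_N+\tr S_N)\,dY$ satisfies $\mathcal Q_N'=2\int Y\cdot J_N$. Also $2|Y\cdot J_N|\le|Y|^2\rho_N+\tr S_N$. Hence $\mathcal Q_N$ converges to a Lipschitz function $\mathcal Q$. Using \eqref{moments} on bounded sets, and the last inequality outside them, we find
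\begin{equation}\label{Q}
\mathfrak d:=\mathcal Q-\iint|Z|^2\bar m\ge0,\qquad\mathcal Q'\le2\iint Y\cdot v\,\bar m+\mathfrak d .
\end{equation}

\subsection{The entropy inequality}

We use a second gauge, of the kind used for bracketing in \cite{LS}. Tile the plane by translates of a square $Q$ of side $R$. If $x,x'$ lie in open tiles with distinct centers $y,y'$, put $\Theta_\square(x,x')=\Arg\frac{x-x'}{y-y'}$. This is smooth on the product of the two tiles, by convexity. If they lie in the same tile, put $\Theta_\square=0$. Conjugation by $U_\square=\exp(i\alpha\sum_{j<k}\Theta_\square(x_j,x_k))$ removes from $D_j$, inside each tile, the fluxes of all the other tiles.

\begin{lem}\label{lem:entropy}
For almost every $T$, we have $\iint\E\,\sigma(m)\ge\iint\sigma(f(0))$.
\end{lem}

\begin{proof}
Concavity and the inequality
\begin{equation}\label{sigma}
\sigma(s)\le\lambda s+e^{-\lambda}
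\end{equation}
show that $\int\sigma(b)$ is weak-$*$ upper semicontinuous on $\{0\le b\le1,\ \int wb\le C\}$, provided that $w\ge0$ and $e^{-\epsilon w}$ is integrable for every $\epsilon>0$.

Let $n_k$, $k\in\frac{2\pi}R\Z^2$, be the occupation numbers of the modes $u_k=R^{-1}\mathbf 1_Qe^{ik\cdot x}$. Translate these modes to $LY+Q$, and let $\mathsf h_N(T,Y)$ be the Shannon entropy of the law of $(n_k)$ in $U_\square\Psi$, for the tiling that contains $LY+Q$. The von Neumann entropy is unitarily invariant and is at most the Shannon entropy in any basis. By subadditivity, and averaging over tilings,
\begin{equation}\label{subadd}
-N^{-1}\Tr\Gamma_N\log\Gamma_N\le R^{-2}\int\mathsf h_N(T,Y)\,dY .
\end{equation}

We have $\sum_k\la k\ra^{1/2}n_k\lesssim\cT_Q$, since $H^1(Q)$ embeds in periodic $H^{1/4}$. On the set where $LY+3Q$ contains $n\ge1$ particles, Lemma \ref{lem:hardy} bounds the expectation of $\cT_{LY+Q}$ in $U_\square\Psi$ by $Cn^3e_{LY+3Q}$. Since $\la k\ra^{1/8}\le n+n^{-3}\la k\ra^{1/2}$, we deduce from \eqref{n} and \eqref{average} that
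\[
\int\sum_k\big(\la k\ra^{1/8}+|Y|^2\big)\la n_k\ra\,dY\le C_R .
\]
By subadditivity and \eqref{sigma}, the modes with $|k|>\Lambda$ or $|Y|>\Lambda$ contribute to \eqref{subadd} an amount that tends to $0$ as $\Lambda\to\infty$, uniformly in $N$.

The law of the remaining modes converges weakly to their law in $\omega_{T,Y}$. Indeed, for observables supported in the tile, the two gauges differ only by phases due to nearby particles, as in \eqref{shift}. Let $\mathsf h^R(T,Y)$ be the entropy of $(n_k)$ in $\omega_{T,Y}$. By concavity, after integration over an arbitrary time interval,
\[
\iint\sigma(f(0))\le R^{-2}\int\mathsf h^R(T,Y)\,dY\quad\text{for almost every }T .
\]

Now let $R\to\infty$ through the integers. Regard $m_R(k)=\omega_m(n_k)=\int|\hat u_k|^2m\,dv$ as a step function, on cells of measure $R^{-2}$. The explicit form of $\hat u_k$ gives $m_R\rightharpoonup m$ and $\int\la v\ra^{1/8}m_R\lesssim\int\la v\ra^{1/8}m$. Partition $\cM$ into $I$ sets, with $\nu_{T,Y}$-measures $\nu_i$ and barycenters $m^i$. Then
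\[
\mathsf h^R\le\log I+R^2\sum_i\nu_i\int\sigma(m^i_R)\,dv,\qquad\text{so}\qquad\limsup_{R\to\infty}R^{-2}\mathsf h^R\le\sum_i\nu_i\int\sigma(m^i)\,dv .
\]
Refine the partition, and use semicontinuity once more, on $\nu_{T,Y}\otimes dv$. The limit superior is at most $\E\int\sigma(m)\,dv$. The case $I=1$ and \eqref{sigma} give the integrable majorant $C\int\la Z\ra^2\bar m\,dv+Ce^{-|Y|^2}$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Weak-strong uniqueness}

Let $\mathcal L=\partial_T+v\cdot\nabla_Y+\beta F[f]\cdot\nabla_v$, so that $\mathcal Lh=0$. For large $R$, put
\[
\ell=\zeta(Z/R)(h-|Z|^2),\qquad h_R=|Z|^2+\ell,\qquad f_R=(1+e^{h_R})^{-1},\qquad\delta=m-f,
\]
\[
\eta=m\log\frac m{f_R}+(1-m)\log\frac{1-m}{1-f_R},\qquad\mathcal K=\mathfrak d+\iint h_R\,\E\delta=\mathcal Q-\iint|Z|^2f+\iint\ell\,\E\delta .
\]
Constants below are independent of $R$. The function $\mathcal K$ is absolutely continuous by \eqref{mean}, and $\mathcal K(0)=0$. We have $\eta=-\sigma(m)+mh_R+\log(1+e^{-h_R})$, and $\iint\sigma(f)$ is conserved. Hence Lemma \ref{lem:entropy} gives
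\begin{equation}\label{coercive}
\mathfrak d+\iint\E\eta\le\mathcal K+Ce^{-cR^2}.
\end{equation}

Next, $\eta\ge m\log(m/f_R)-m+f_R\ge(\sqrt m-\sqrt{f_R})^2$. If $m\le e^2f_R^{1/2}$, this implies $|m-f_R|\lesssim f_R^{1/4}\eta^{1/2}$. Otherwise it implies $\eta\ge m(1-\frac12\log f_R)\gtrsim\la Z\ra^2m$. In both cases,
\begin{equation}\label{pointwise}
\la Z\ra^2|\delta|\lesssim\eta+e^{-c|Z|^2}\big(\eta^{1/2}+e^{-cR^2}\big).
\end{equation}

Test \eqref{mean} with the compactly supported Lipschitz function $\ell$, and use \eqref{Q}. There are two cancellations:
\[
\int\big(\delta F[f]+fF[\delta]\big)\cdot v\,dv=0,\qquad\int fF[\delta]\cdot\nabla_vh\,dv=0 .
\]
The first follows from the antisymmetry of $\perp$. The second holds because $f$ is a function of $h$ and $\dive_vF=0$. What remains is
\[
\mathcal K'\le\mathfrak d+\iint\E\Big[\delta\,\mathcal Lh_R+\beta fF[\delta]\cdot\nabla_v(h_R-h)+\beta\,\delta F[\delta]\cdot\nabla_v\ell\Big].
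\]
Since $|\mathcal Lh_R|\lesssim|Z|^2\mathbf 1_{|Z|\ge R}$, the first term in brackets contributes $\lesssim\iint\E\eta+e^{-cR^2}$, by \eqref{pointwise}. The second contributes $O(e^{-cR^2})$.

For the third, let $d=\int\la Z\ra^2|\delta|\,dv$ and $d_k=\int\la v\ra^k|\delta|\,dv$. If $d\ge1$, then splitting at $|v|=d^{1/4}$ and using $|\delta|\le1$ gives $d_k\lesssim d^{(k+2)/4}$ for $k=-1,0,1$. We also have $|F[\delta]|\lesssim d_0|v|+d_1$ and $|\nabla_v\ell|\lesssim\min(\la Z\ra,R^2/\la v\ra)$. Therefore
\[
\int|\delta F[\delta]\cdot\nabla_v\ell|\,dv\lesssim\min\big(d^2,\ R^2(d_0^2+d_1d_{-1})\big)\lesssim R^2\min(d^2,d).
\]
By \eqref{pointwise}, $\min(d^2,d)\lesssim\int\eta\,dv+e^{-cR^2-c|Y|^2}$. With \eqref{coercive}, we conclude that
\[
\mathcal K'\le CR^2\big(\mathcal K+Ce^{-cR^2}\big),\qquad\text{and so}\qquad\mathcal K(T)\lesssim e^{(CT-c)R^2}.
\]
Let $R\to\infty$. By \eqref{coercive} and \eqref{pointwise}, $\mathfrak d=0$ and $m=f$ almost everywhere on $[0,c/2C]$. Then $\mathcal K$ vanishes on this interval for every $R$, and we can iterate until we reach $T_*$. By Step II and continuity in time, $\mu_T$ is the point mass at $f(T)$. As the subsequence was arbitrary, Theorem \ref{thm:chaos} follows. \qed

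\section{The Hydrodynamic Limit}

In this section we prove Theorem \ref{thm:euler}. The anyon gas obeys the same conservation laws as a free gas:
\begin{equation}\label{laws}
\partial_T\rho_N+\dive J_N=0,\qquad\partial_TJ_N+\dive S_N=\frac1{4N}\nabla\Delta\rho_N .
\end{equation}
To justify the second, let $V_s$ be the unitary group which moves all particles along the flow of a test vector field, with parallel transport and the square root of the Jacobian. It preserves the test functions supported off the diagonals, where the connection is flat. So $V_sHV_s^*$ is given by the same expression in the $D_j$ as for free particles. In particular it is differentiable in $s$ as a bounded form on the form domain, on which $V_s$ is strongly continuous. Now divide $\partial_t\la V_s\ra=i\la(H-V_sHV_s^*)V_s\ra$ by $s$ and let $s\to0$.

By \eqref{laws}, the first two limits in \eqref{moments} hold uniformly in time. Put
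\[
h=\tfrac12|v-u|^2-2\pi r,\qquad f=\mathbf 1_{h<0},\qquad\varepsilon(m)=\int|h|\,|m-f|\,dv=\int hm\,dv+\pi r_+^2 .
\]
With $E_0=\lim N^{-1}\Tr(H\Gamma_N)$, define
\[
\mathcal E(T)=E_0+2\pi r_\infty+\int\Big[-u\cdot J_{\bar m}+\big(\tfrac12|u|^2-2\pi(r+r_\infty)\big)\rho_{\bar m}+\pi r_+^2\Big]dY .
\]
Then $\mathcal E(0)=0$. By \eqref{moments} and $\int\rho_{\bar m}\le1$,
\[
\mathcal E\ge\int\E\,\varepsilon(m)\,dY+\frac12\int\tr\mathfrak D\quad\text{for almost every }T.
\]
Let $\Sigma$ be the traceless symmetric part of $\nabla u$. By \eqref{Eulerreg},
\[
(\partial_T+v\cdot\nabla_Y)h=-h\dive u-\Sigma:(v-u)^{\otimes2}+O(h\mathbf 1_{r<0}),\qquad\frac d{dT}\int\pi r_+^2=-\int\pi r_+^2\dive u .
\]
Testing the limit of \eqref{laws}, we therefore obtain
\begin{equation}\label{dE}
\mathcal E'\le C\mathcal E-\iint\Sigma:(v-u)^{\otimes2}\,\bar m .
\end{equation}
The last term is of first order in the deformation of the Fermi sea, and so is not controlled for free fermions. For anyons it is controlled by \eqref{isotropy}.

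\begin{lem}\label{lem:iso}
For almost every $(T,Y)$, we have $\big|\int\Sigma:(v-u)^{\otimes2}\,\bar m\,dv\big|\lesssim\E\,\varepsilon(m)$.
\end{lem}

\begin{proof}
This is clear if $r\le0$. Both the claim and \eqref{isotropy} are invariant under translations and dilations in $v$. So for $r>0$ we may assume that $u=0$ and $4\pi r=1$. Since $\{|h|<s\}$ has measure $O(s)$, we have $\int|m-f|\lesssim\varepsilon^{1/2}$.

Let $g_0$ be the traceless quadratic form with $v^\perp\cdot\nabla g_0=\Sigma:v^{\otimes2}$, and put
\[
g=\zeta g_0,\qquad s_m=\int\zeta(v)\,\Sigma:v^{\otimes2}\,m\,dv,\qquad b_m=\int m\nabla g\,dv .
\]
Testing \eqref{isotropy} with $g$ gives
\[
r\,\E s_m=\E\big[J_m^\perp\cdot b_m-(\rho_m-r)s_m\big].
\]
The quantities $\rho_m-r$, $s_m$, $b_m$ and $J_m$ all vanish at $m=f$. Hence
\[
|\rho_m-r|+|s_m|\lesssim\varepsilon^{1/2},\qquad|b_m|\lesssim\min(1,\varepsilon^{1/2}),\qquad|J_m|\lesssim\varepsilon^{1/2}+\varepsilon .
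\]
So $|\E s_m|\lesssim\E\varepsilon$. Finally, $\int(1-\zeta)|v|^2m\lesssim\varepsilon$.
\end{proof}

By \eqref{dE}, Lemma \ref{lem:iso} and Gronwall's inequality, $\mathcal E=0$. Thus $m=f$ almost surely, which proves the convergence of $(\rho_N,J_N)$.

For the last assertion, it suffices by \eqref{WB} to consider $B(\varphi,A)$. By \eqref{shift}, we may replace $A$ by $\bar A=n^{-1}\sum_{j=1}^n\tau_{jz}A$, with $z\ne0$ fixed. The Cauchy-Schwarz inequality then bounds the limit superior by $C\iint|\varphi|\,\omega_f(|\bar A-\omega_f(A)|^2)\,dY\,dT$. This tends to $0$ as $n\to\infty$, which proves Theorem \ref{thm:euler}. \qed

\section{Local Estimates}\label{sec:local}

In this section we prove Theorem \ref{thm:local}. We need the following result of Lundholm and Seiringer \cite[Theorem 2.1]{LS}: the Neumann ground state energy of $n$ ideal anyons in the unit square is at least $cn^2-Cn$, uniformly for statistics parameters in $[\frac12,1]$, measured from the bosonic point. Our parameter corresponds to $1-\alpha$. The fluxes outside a square can be gauged away, and so \eqref{n} follows.

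\subsection{Hardy inequalities}

Put $I_Q=\sum_{j\ne k}\mathbf 1_Q(x_j)\mathbf 1_Q(x_k)|x_j-x_k|^{-2}$. The first half of the next proof is the angular momentum argument of \cite{LSo}.

\begin{lem}\label{lem:hardy}
Let $0\le\alpha\le\frac12$. Then $\la\Psi,I_Q\Psi\ra\lesssim n^2e_{3Q}(\Psi)$, where both integrals are restricted to $\{n_{3Q}=n\}$. The form domain of $H$ is the antisymmetric part of $H^1$.
\end{lem}

\begin{proof}
Write $x_{1,2}=c\pm x/2$ and $d=\min_{k\ge3}|x_k-c|$. On the disc $|x|<2d$, the other fluxes are removed by a gauge transformation which is even in $x$. The angular momenta in $x$ then lie in $2\Z+1+\alpha$. So on each circle about $0$ in this disc, $\int|x|^{-2}|\Psi|^2\le\int|(D_1-D_2)\Psi|^2$.

If $|x|\ge2d$, then $|x|^{-2}\le2(|x|^2+|x_k-c|^2)^{-1}$ for some $k$ with $x_k\in\frac52Q$. Apply Hardy's inequality in $(x,x_k-c)\in\R^4$ to $|\Psi|$, with $x_1,x_2,x_k$ smoothly cut off to $3Q$, and use the diamagnetic inequality. Summing over pairs and triples gives the bound.

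Summing over a covering by squares shows, for fixed $N$, that $\|\Psi/|x_1-x_2|\|$ is controlled by the form norm. The case $\alpha=0$ shows that it is also controlled by the $H^1$ norm. So the two norms are equivalent. The diagonals have codimension two, and hence test functions supported off them are dense in $H^1$.
\end{proof}

For the canonical kinetic energy the loss is only logarithmic. See \cite{FHLS} for a discussion of the optimal constant.

\begin{lem}\label{lem:fermi}
We have $n_Q^2\lesssim\cT_Q$ and $I_Q\lesssim\log^2(2+n_{2Q})\,\cT_{2Q}$.
\end{lem}

\begin{proof}
The Neumann energy of $n$ fermions in a square of side $s$ is $\gtrsim n(n-1)/s^2$. This gives the first bound. For the second, consider $n\ge2$ fermions in the plane, and let $X_l=4^l\sum_{j\ne k}\mathbf 1(|x_j-x_k|<2^{-l})$ for $l\in\Z$. Then
\[
X_l\le n^24^l,\qquad X_l\lesssim H_0,\qquad X_l\lesssim n^22^{-l}H_0^{3/2}.
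\]
The middle bound follows from the Neumann bound by averaging over tilings of side $2^{1-l}$. The last follows from $|\phi(x)|\lesssim|x|^{1/2}\|\phi\|_{\dot H^{3/2}}$, which holds for odd $\phi$ on $\R^2$. If $\Psi_b$ is the spectral piece of $\Psi$ with $H_0\sim4^b$, we get
\[
\|X_l^{1/2}\Psi_b\|\lesssim\min(1,n2^{-|l-b|/2})\,2^b\|\Psi_b\| .
\]
Young's inequality on $\Z$ gives $\sum_{j\ne k}|x_j-x_k|^{-2}\lesssim\sum_lX_l\lesssim(\log n)^2H_0$.

To localize, take a smooth partition $\kappa_0^2+\kappa_1^2=1$ with $\kappa_0\in C_c^\infty(2Q)$ equal to $1$ on $Q$. Insert it in each variable, and apply the above to the variables carrying $\kappa_0$. The IMS error is $O(n_{2Q})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

By translation, we place the observable at the origin and write $\chi=\chi_0$. Let the test functions in $A$ be supported in the disc of radius $R$, and let $Q_0$ contain the disc of radius $3\la R\ra+1$. For $u\in C_c^\infty(Q)$, the commutator $[\cT_Q,a^*(u)]=a^*(u-\Delta u)$ is bounded. Thus $a(u)$ and $a^*(u)$ are bounded on the form domain of $\cT_Q$.

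\emph{Step I. (Energy bounds)} We may assume $Q\supset Q_0$. By \eqref{G}, $W_Q\lesssim n_{Q'}I_{Q'}$ for a larger square $Q'$. Lemma \ref{lem:hardy} therefore gives the rough bound $\|\cT_Q^{1/2}U\chi\Psi\|^2\lesssim(1+\alpha^2M^3)\|\Psi\|_0^2$. Use this on $2Q'$, together with Lemma \ref{lem:fermi}, to get
\begin{equation}\label{Wsmall}
\alpha^2\|W_Q^{1/2}AU\chi\Psi\|^2\lesssim\alpha^2M\log^2(2+M)\,(1+\alpha^2M^3)\|\Psi\|_0^2\lesssim\alpha^{21/20}\|\Psi\|_0^2 .
\end{equation}
The case $A=1$ yields both parts of \eqref{T}.

The covariant energy density of $U^*\Phi$ at $x$ is $\|(p+\alpha\sum_kG(x,x_k))\psi(x)\Phi\|^2$. For $x\notin Q_0$, the operator in this norm commutes with $A$, by \eqref{G}. For $x\in Q_0$, we use \eqref{T} and \eqref{Wsmall}. Finally, if $n$ counts the particles in the support of $\xi$, then
\begin{equation}\label{dchi}
|\nabla_j\chi|\lesssim M^{-1}|\nabla\xi(x_j)|\,\mathbf 1(n\ge M).
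\end{equation}
These facts prove \eqref{bdd}, and the same bounds for $A(0)\chi$.

\emph{Step II. (Commutators)} By \eqref{dchi}, we have $\sum_j|\nabla_j\chi|^2\lesssim M^{-3}n^2$ and $|\sum_j\nabla_j\chi|\lesssim M^{-2}n^2$. By \eqref{n}, both
\[
[H,\chi]=-\frac i2\sum_j\{D_j,\nabla_j\chi\}\qquad\text{and}\qquad[P,\chi]=-i\sum_j\nabla_j\chi
\]
are $O_0(M^{-3/2})=O_0(\alpha^{21/20})$. By \eqref{G}, $[W_{\R^2},A]=[W_{Q_0},A]$, which is controlled by \eqref{Wsmall}. So \eqref{expand} gives
\[
[H,\wt A]=\wt{[H_0,A]}+\alpha\wt{[H_1,A]}+O_0(\alpha^{21/20}),\qquad[P,\wt A]=\wt{[P,A]}+\alpha\wt{[P_1,A]}+O_0(\alpha^{21/20}).
\]
We have $i\nabla_y\wt A(y)=[P,\wt A(y)]$, and $[H_0,A]=[P,A']$ when $A\in\fA_1$. Thus \eqref{free} and \eqref{Heis} follow once we know that $[H_1,A]$ and $[P_1,A]$ are compact.

\emph{Step III. (Compactness)} By \eqref{G}, these commutators are unchanged if $G(x,x')$ is multiplied by a smooth cutoff in $x$ equal to $1$ on $Q_0$. After this, $G$ is supported in some $Q\times Q$. Write $\cT=\cT_{2Q}$. By the Leibniz rule and by taking adjoints, it suffices to show that $\cT^{-1/2}X\cT^{-1/2}$ is compact when $X$ is $[H_1,a^*(u)]$ or $[P_1,a^*(u)]$. Since $\dive K=0$,
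\[
\la\Psi,X\Phi\ra=\iint_{Q\times Q}\big\la\psi(x')\psi(x)\Psi,\ \big(b_0(x,x')+b_1(x,x')\cdot\nabla_{x'}\big)\psi(x')\Phi\big\ra\,dx\,dx'
\]
with $|b_i|\lesssim|x-x'|^{-1}$. On $|x-x'|>\delta$, the integral in $x$ produces annihilation operators of norm $\lesssim\log^{1/2}(2/\delta)$. On $|x-x'|\le\delta$, we use the Cauchy-Schwarz inequality. This gives
\[
|\la\Psi,X\Phi\ra|\lesssim\big(\log^{1/2}(2/\delta)\,\|n_Q^{1/2}\Psi\|+\delta\|I_Q^{1/2}\Psi\|\big)\|\cT^{1/2}\Phi\| .
\]
The form $X$ raises the particle number by one, so we may choose $\delta=\epsilon/n$ on the sector $n_{2Q}=n$ of $\Psi$. By Lemma \ref{lem:fermi},
\[
\|\cT^{-1/2}X^*\Psi\|\le C_\epsilon\|\cT^{1/3}\Psi\|+C\epsilon\|\cT^{1/2}\Psi\| .
\]
Since $\cT$ has compact resolvent and $\epsilon$ is arbitrary, the proof is complete. \qed

\section{Regular Solutions and Initial States}\label{sec:data}

\begin{lem}
If $h_0$ satisfies \eqref{regular}, then \eqref{CSV} has a regular solution on some $[0,T_*]$ with $f(0)=(1+e^{h_0})^{-1}$.
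\end{lem}

\begin{proof}
Consider the convex set of continuous fields $(\rho,J)$ with $|(\rho,J)|+|\nabla_Y(\rho,J)|\le\Lambda\la Y\ra^{-2}$, and take $(1+\beta\Lambda)T_*$ small. The characteristics of such a field satisfy $|v(T)-v(0)|\le\frac12\la v(0)\ra$. Hence
\[
\int_0^{T_*}\la v(T)\ra\la Y(T)\ra^{-2}dT\lesssim\min\big(1,T_*\la v(0)\ra\big).
\]
The linearized equations then bound the derivative of the flow, and of its inverse, by
\[
C\big(1+\beta\Lambda\min(1,T_*\la v\ra)\big).
\]
So the transported $h$ satisfies \eqref{regular}. Also $f+|\nabla_Zf|\le Ce^{-c|Z|^2}$, with constants independent of $\Lambda$. For large $\Lambda$, the map $(\rho,J)\mapsto(\rho_f,J_f)$ therefore preserves the set. The same linearized equations bound the derivative of the flow with respect to the field, in the uniform norm, by $C\beta T_*\la v\ra$. Thus the map is a contraction for small $T_*$.
\end{proof}

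\begin{lem}
Let $\alpha\to0$, and let $f_0\in\cX$ satisfy $\iint f_0=1$ and $\iint|Z|^2f_0<\infty$. There are states which are well prepared for $f_0$ and satisfy $(\rho_N,J_N)\to(\rho_{f_0},J_{f_0})$ and $\int\tr S_N\to\iint|v|^2f_0$. If the entropy condition is dropped, the states can be taken pure.
\end{lem}

\begin{proof}
By a diagonal argument, we may assume that $f_0$ is a step function on finitely many cubes, with values below $1$. Let $Q$ have side $R$, and put $R'=R-\sqrt R$. Choose a real $\kappa\in C_c^\infty(Q)$ with $\sum_{l\in R'\Z^2}\kappa^2(\cdot+l)=1$ and $|\nabla\kappa|\lesssim R^{-1/2}$. The functions
\[
\kappa(x-y)e^{ik\cdot x}/R',\qquad y\in R\Z^2,\quad k\in\tfrac{2\pi}{R'}\Z^2,
\]
are orthonormal, and the points $(y/L,k)$ have asymptotic density $N(R'/R)^2$. Consider the Slater determinants which occupy a prescribed number $N\iint_{\mathcal C}f_0+O(1)$ of these modes in each cube $\mathcal C$, and $N$ modes in all. Take their uniform mixture, or any one of them, and apply $U_\square^*$.

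Each tile contains $O(R^2)$ particles. By Lemma \ref{lem:fermi}, the energy per particle and the current differ from their free values by $O_R(\alpha)$. In $\W(\varphi\otimes g_A)$, displacements within a tile carry a phase $O_R(\alpha)$, and the others contribute $O(1/R)$. Stirling's formula gives the entropy of the mixture. Letting $N\to\infty$ and then $R\to\infty$ proves the lemma.
\end{proof}

Taking $f_0=\mathbf 1(|v-u|^2<4\pi\varrho)$ gives initial states for Theorem \ref{thm:euler}.

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

\bibitem{ALG} A. Ataei, D. Lundholm, and T. Girardot, \emph{Microscopic derivation of the stationary Chern-Simons-Schr\"odinger equation for almost-bosonic anyons}, arXiv:2504.17488.

\bibitem{BPS} N. Benedikter, M. Porta, and B. Schlein, \emph{Mean-field evolution of fermionic systems}, Comm. Math. Phys. 331 (2014).

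\bibitem{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics} 1 and 2, 2nd ed., Springer.

\bibitem{BDS} Y. Brenier, C. De Lellis, and L. Sz\'ekelyhidi, \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).

\bibitem{CHPS} T. Chen, C. Hainzl, N. Pavlovi\'c, and R. Seiringer, \emph{Unconditional uniqueness for the cubic Gross-Pitaevskii hierarchy via quantum de Finetti}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{CSWZ} X. Chen, S. Shen, J. Wu, and Z. Zhang, \emph{The derivation of the compressible Euler equation from quantum many-body dynamics}, arXiv:2112.14897.

\bibitem{CS} X. Chen and P. Smith, \emph{On the unconditional uniqueness of solutions to the infinite radial Chern-Simons-Schr\"odinger hierarchy}, Anal. PDE 7 (2014).

\bibitem{CWWH} Y.-H. Chen, F. Wilczek, E. Witten, and B. I. Halperin, \emph{On anyon superconductivity}, Int. J. Mod. Phys. B 3 (1989).

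\bibitem{CLS} J. J. Chong, L. Lafleche, and C. Saffirio, \emph{From many-body quantum dynamics to the Hartree-Fock and Vlasov equations with singular potentials}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979).

\bibitem{ES} G. L. Eyink and H. Spohn, \emph{Space-time invariant states of the ideal gas with finite number, energy, and entropy density}, in On Dobrushin's Way, Amer. Math. Soc., 2000.

\bibitem{FHL} A. L. Fetter, C. B. Hanna, and R. B. Laughlin, \emph{Random-phase approximation in the fractional-statistics gas}, Phys. Rev. B 39 (1989).

\bibitem{FHLS} R. L. Frank, T. Hoffmann-Ostenhof, A. Laptev, and J. P. Solovej, \emph{Hardy inequalities for large fermionic systems}, arXiv:2403.12640.

\bibitem{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

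\bibitem{GL} T. Girardot and J. Lee, \emph{Derivation of the Chern-Simons-Schr\"odinger equation from the dynamics of an almost-bosonic-anyon gas}, arXiv:2412.13080.

\bibitem{GR} T. Girardot and N. Rougerie, \emph{Semiclassical limit for almost fermionic anyons}, Comm. Math. Phys. 387 (2021).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

\bibitem{GM} F. Golse and J. M\"oller, \emph{Quantum velocity averaging (or not\dots) in the semiclassical regime}, arXiv:2503.09924; \emph{Velocity averaging for the Wigner equation with electromagnetic fields}, arXiv:2609.21885.

\bibitem{HLR} B. I. Halperin, P. A. Lee, and N. Read, \emph{Theory of the half-filled Landau level}, Phys. Rev. B 47 (1993).

\bibitem{LR} O. E. Lanford and D. W. Robinson, \emph{Approach to equilibrium of free quantum systems}, Comm. Math. Phys. 24 (1972).

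\bibitem{LT} J. Lee and A. Triay, \emph{Gross-Pitaevskii dynamics for almost-bosonic anyons}, arXiv:2612.16663.

\bibitem{LuRo} D. Lundholm and N. Rougerie, \emph{The average field approximation for almost bosonic extended anyons}, J. Stat. Phys. 161 (2015).

\bibitem{LS} D. Lundholm and R. Seiringer, \emph{Fermionic behavior of ideal anyons}, Lett. Math. Phys. 108 (2018).

\bibitem{LSo} D. Lundholm and J. P. Solovej, \emph{Hardy and Lieb-Thirring inequalities for anyons}, Comm. Math. Phys. 322 (2013).

\bibitem{MUK} T. Makino, S. Ukai, and S. Kawashima, \emph{Sur la solution \`a support compact de l'\'equation d'Euler compressible}, Japan J. Appl. Math. 3 (1986).

\bibitem{NY} B. Nachtergaele and H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. 243 (2003).

\bibitem{NS} H. Narnhofer and G. L. Sewell, \emph{Vlasov hydrodynamics of a quantum mechanical model}, Comm. Math. Phys. 79 (1981).

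\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg-Landau models}, Lett. Math. Phys. 22 (1991).

\end{thebibliography}
\end{document}
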